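\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,epigraph,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\wt}{\widetilde}
\setlist{topsep=2pt,itemsep=0pt}

\title{\bf Hyperbolic actions and exact stable commutator length for subsurface homeomorphisms}
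\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(S\) be a closed oriented surface of genus at least two. For every essential subsurface, we show that the inclusion of its homeomorphism group into \(\Homeo_0(S)\) preserves stable commutator length exactly, and that all homogeneous quasi-morphisms and all bounded cohomology classes extend with the same norm. We also classify the cobounded actions of \(\Homeo_0(S)\) on unbounded quasi-trees: they are the actions on quasi-lines given by quasi-morphisms. Finally, we determine which families of subsurfaces can act non-elementarily in one cobounded action on a hyperbolic graph.
\end{abstract}

\tableofcontents

\section{Introduction}

\epigraph{\it Only connect \dots}{E.~M.~Forster,\\ \textit{Howards End (1910)}}

Much of our knowledge of mapping class groups comes from their actions on Gromov hyperbolic spaces, such as curve graphs and the quasi-trees of Bestvina, Bromberg and Fujiwara \cite{BBF}. Bowden, Hensel and Webb \cite{BHW} brought this method to groups of surface homeomorphisms. Using the fine curve graph, they found unbounded quasi-morphisms in every positive genus and answered a question of Burago, Ivanov and Polterovich \cite{BIP}. The last non-orientable cases were settled by B\"oke \cite{Boke}.

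The fine curve graph does not see homeomorphisms supported in a proper essential subsurface. To study them, Jia and Long \cite{JL} introduced fine projection complexes. Their main theorems assert that cobounded actions on unbounded quasi-trees exist, and that certain subsurfaces carry a homeomorphism with positive stable commutator length. This paper replaces the first statement by a classification and the second by an exact formula.

Throughout, \(S\) is a connected closed oriented surface of genus at least two and \(G=\Homeo_0(S)\). A compact subsurface is \emph{essential} if none of its boundary curves bounds a disc in \(S\). It may be disconnected, sporadic, or equal to \(S\). For a surface \(X\), we denote by \(G_X\) the group of homeomorphisms that are isotopic to the identity through an isotopy supported in a compact subset of \(\inte X\). Thus \(G_\Sigma<G\) for \(\Sigma\subset S\). We write \(Q(H)\) for the space of homogeneous quasi-morphisms on a group \(H\).

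\subsection{Actions on quasi-trees}

Our first result describes all actions on quasi-trees. It assumes neither continuity nor coboundedness.

\begin{theorem}\label{thm:tree}
Let \(M\) be any connected closed surface, and let \(H=\Homeo_0(M)\) act by isometries on a quasi-tree \(X\) with base point \(o\). Then there is \(\varphi\in Q(H)\) such that
\[\sup_{g\in H}\big|\,d(o,go)-|\varphi(g)|\,\big|<\infty.\]
If \(X\) is unbounded and the action is cobounded, then \(X\) is a quasi-line. Up to coarsely equivariant quasi-isometry, such actions are in bijection with the one-dimensional subspaces of \(Q(H)\).
\end{theorem}

In particular, the existence statement \cite[Theorem~1.1]{JL} holds in positive genus by \cite{BHW}, but quasi-lines are the only examples. A fine projection complex with a cobounded action therefore cannot be a quasi-tree with more than two ends. Remark~\ref{rem:barrier} points out the step of \cite{JL} that is affected. We use no result of that paper.

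\subsection{Actions on hyperbolic graphs}

Hyperbolic graphs are much more flexible than quasi-trees. The blown-up complexes of \cite{JL} are meant to make the groups \(G_\Sigma\) act non-elementarily, for a collection of pairwise overlapping or isotopic subsurfaces that are non-sporadic or once-bordered tori. We determine all the collections that can occur, and we realise each of them by a cobounded action.

\begin{theorem}\label{thm:family}
For a set \(\W\) of isotopy classes of connected essential subsurfaces of \(S\), the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item \(G\) acts by isometries on a geodesic hyperbolic space so that, for connected essential \(\Sigma\), the group \(G_\Sigma\) is of general type if and only if \(\Sigma\in\W\).
\item \(G\) has a hyperbolic Cayley graph on which \(G_\Sigma\) is of general type for \(\Sigma\in\W\) and elliptic for every other connected essential \(\Sigma\).
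\item \(\W\) is closed under passing to larger connected essential subsurfaces, and no two members of \(\W\), distinct or not, have disjoint representatives.
\end{enumerate}
\end{theorem}

Condition (iii) excludes annuli. It allows pairs of pants, four-holed spheres and infinitely many isotopy classes. The proof rests on a version of Behrstock's inequality \cite{Beh} for annuli that are not taken up to isotopy (Proposition~\ref{prop:behrstock}). We then count chains of curtains, an idea due to Genevois \cite{Gen} and to Petyt, Spriano and Zalloum \cite{PSZ,PZ}.

\subsection{Extension of quasi-morphisms}

For a subsurface \(\Sigma\) that is non-sporadic or a once-bordered torus, the theorems of \cite[\S1.2]{JL} state that \emph{some} quasi-morphism on \(G\) is non-zero on \emph{some} element preserving \(\Sigma\). Earlier examples with positive stable commutator length and without full support are due to Choi \cite{Choi}. We show that every quasi-morphism of every essential subsurface extends, with the optimal defect.

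\begin{theorem}\label{thm:ext}
For every essential subsurface \(\Sigma\subset S\), there is a homomorphism \(L\colon G\to G_\Sigma\) with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For every \(\varphi\in Q(G_\Sigma)\), the map \(\varphi\circ L\) is a \(C^0\)-continuous homogeneous quasi-morphism on \(G\) that extends \(\varphi\) and has the same defect.
\item In every degree, \(L^*\colon H^n_b(G_\Sigma;\R)\to H^n_b(G;\R)\) is an isometric right inverse of the restriction map.
\end{enumerate}
Moreover, every \(f\in G_\Sigma\) satisfies \(\cl_G(f)\leq\cl_{G_\Sigma}(f)\leq\cl_G(f)+2\), and hence
\[\scl_G(f)=\scl_{G_\Sigma}(f).\]
\end{theorem}

So \(\scl_G(f)\) depends neither on the essential embedding of \(\Sigma\) nor on the genus of \(S\). There is also a formula for elements that merely preserve a subsurface. By a \emph{multicurve} we mean a non-empty union of disjoint, pairwise non-isotopic essential simple closed curves.

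\begin{theorem}\label{thm:formula}
Suppose that \(g\in G\) preserves a multicurve \(C\), and let \(U\) range over the components of \(S\setminus C\). Then \(g|_U\in\Homeo_0(U)\), and \(\cl_G(g)\) differs from \(\max_U\cl_{\Homeo_0(U)}(g|_U)\) by at most \(8\). Consequently,
\[\scl_G(g)=\max_U\ \scl_{\Homeo_0(U)}(g|_U).\]
\end{theorem}

Together with a counting quasi-morphism built from curtains, Theorem~\ref{thm:ext} gives an independent proof of the theorems of \cite[\S1.2]{JL} in their largest possible range.

\begin{corollary}\label{cor:positive}
Let \(\Sigma\subset S\) be an essential subsurface. If all its components are annuli, then \(\scl_G\) vanishes on \(G_\Sigma\). Otherwise there are \(g\in G_\Sigma\) and a \(C^0\)-continuous \(\varphi\in Q(G)\) with \(\varphi(g)\neq0\), so that \(\scl_G(g)>0\).
\end{corollary}

For comparison, extension theorems for hyperbolically embedded subgroups are proved in \cite{HO,FPS}, and isometries for stable commutator length between fundamental groups of surfaces are studied in \cite{Mar}. Our proof of Theorem~\ref{thm:ext} is of a different kind. The map \(L\) lifts a homeomorphism to the covers associated with the components of \(\Sigma\), a classical operation in surface dynamics. The point is that it is a retraction up to errors supported in annuli.

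\section{Preliminaries}

This section fixes notation and states the known results that we need.

\subsection{Gromov hyperbolicity}

Write \((x|y)_z=\frac12\big(d(z,x)+d(z,y)-d(x,y)\big)\). A metric space is \emph{hyperbolic} if, for some \(\delta\), all points satisfy \((x|y)_z\geq\min\{(x|w)_z,(y|w)_z\}-\delta\). Every hyperbolic space embeds isometrically in a geodesic hyperbolic space \cite[Theorem~4.1]{BS}. A \emph{quasi-tree} is a geodesic space quasi-isometric to a simplicial tree. Its Gromov boundary is totally disconnected.

Let a group act by isometries on a geodesic hyperbolic space. It is \emph{elliptic} if its orbits are bounded, and \emph{of general type} if it contains two loxodromic elements without a common fixed point on the boundary. We use three standard facts, see \cite[\S3]{CCMT}.
\begin{enumerate}[label=(H\arabic*)]
\item A group fixing three boundary points is elliptic. Hence a subgroup that commutes with a subgroup of general type is elliptic.
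\item A group with an unbounded quasi-convex orbit contains a loxodromic element.
\item If the group fixes the boundary point \(\lim x_n\), then \(g\mapsto\limsup_n\big(d(o,x_n)-d(go,x_n)\big)\) is a quasi-morphism.
\end{enumerate}

\subsection{Quasi-morphisms and stable commutator length}

A \emph{quasi-morphism} on \(H\) is a map \(\varphi\colon H\to\R\) with finite \emph{defect} \(D(\varphi)=\sup|\varphi(gh)-\varphi(g)-\varphi(h)|\). It is at bounded distance from its homogenisation \(g\mapsto\lim\varphi(g^n)/n\). An element of \(Q(H)\) is conjugation invariant, additive on commuting pairs, and bounded by its defect on commutators. We write \(\cl_H\) for commutator length and \(\scl_H(g)=\lim\cl_H(g^n)/n\). For perfect \(H\), Bavard duality \cite{Bav} shows that \(\scl_H(g)>0\) if and only if \(\varphi(g)\neq0\) for some \(\varphi\in Q(H)\).

If \(0\neq\varphi\in Q(H)\) and \(C\) is large, then \(\{g:|\varphi(g)|<C\}\) generates \(H\), and \(\varphi\) is a quasi-isometry from the associated Cayley graph to \(\R\) \cite[Lemma~4.15]{ABO}.

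Bounded cohomology is that of discrete groups, with real coefficients. A group \(K\) is \emph{boundedly acyclic} if \(H^n_b(K)=0\) for all \(n>0\). In that case, for every group \(H\), the projection \(H\times K\to H\) induces an isomorphism in bounded cohomology \cite{MN,MR}.

\subsection{Surface homeomorphisms}\label{subsec:homeo}

Fix a hyperbolic structure \(S=\Hy/\Gamma\). Each \(g\in G\) has a unique lift \(\wt g\) commuting with \(\Gamma\), obtained by lifting an isotopy. The map \(g\mapsto\wt g\) is a homomorphism. Since \(\wt g\) has bounded displacement, it extends by the identity to \(\partial\Hy\).

We use the isotopy extension and fragmentation theorems of \cite{EK}. By the latter, \(G_X\) is generated by the groups \(G_D\) for discs \(D\subset X\). Moreover, for a closed surface, some finite product \(G_{D_1}\cdots G_{D_k}\) is a neighbourhood of the identity.

Let \(D\subset\inte D'\) be discs. Choose \(b\in G_{D'}\) such that the discs \(b^k(D)\), \(k\geq0\), are disjoint and converge to a point. Following Anderson \cite{And}, for \(g\in G_D\) we have
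\begin{equation}\label{eq:anderson}
g=[a(g),b],\qquad\text{where } a(g)=\prod_{k\geq0}b^kgb^{-k}\in G_{D'}.
\end{equation}
Hence every \(G_X\) is perfect, and every \(\varphi\in Q(G)\) is bounded on a neighbourhood \(V\) of the identity. As in \cite{BHW}, it follows that \(\varphi\) is continuous: given \(g\) and \(n\), every \(g'\) close to \(g\) satisfies \(g^{-n}g'^n\in V\), so that \(n|\varphi(g')-\varphi(g)|\leq\sup_V|\varphi|+D(\varphi)\).

\begin{lemma}\label{lem:annuli}
Let \(\A\) be a finite disjoint union of compact annuli.
\begin{enumerate}[label=(\alph*)]
\item Every element of \(G_\A\) is a product of two commutators in \(G_\A\), and \(G_\A\) is boundedly acyclic.
\item Suppose that \(\A\) lies in the interior of a compact oriented surface \(X\), with non-contractible and pairwise non-isotopic cores. Then every element of \(G_X\) supported in \(\inte\A\) belongs to \(G_\A\).
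\end{enumerate}
\end{lemma}
\begin{proof}
(a) It suffices to treat one annulus. A given element lies in the perfect group \(G_{A'}\) of a thinner annulus \(A'\), and some \(t\in G_\A\) makes the annuli \(t^k(A')\), \(k\geq0\), disjoint. In this situation every product of commutators of \(G_{A'}\) is a product of two commutators of \(G_\A\), by \cite[Theorem~2.2]{BIP}. Bounded acyclicity of \(G_{S^1\times\R}\) is proved in \cite{MN}.

(b) The element is the product of an element of \(G_\A\) and of powers of the Dehn twists about the cores. These twists are independent in the mapping class group of \(X\) relative to \(\partial X\) \cite[Chapter~3]{FM}, so all exponents vanish.
\end{proof}

\section{Actions on quasi-trees}

In this section we prove Theorem~\ref{thm:tree}. The obstruction to branching is the connectedness of \(H=\Homeo_0(M)\). To use it for an abstract action we need the following lemma, whose proof is the device of Calegari, Freedman and Cornulier \cite{CF}.

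\begin{lemma}\label{lem:bounded}
For any isometric action of \(H\) on a metric space with base point \(o\), the function \(|g|=d(o,go)\) is bounded on a neighbourhood of the identity.
\end{lemma}
\begin{proof}
By fragmentation, it suffices to bound it on \(G_D\) for a disc \(D\). Suppose that \(g_n\in G_D\) and \(|g_n|\geq n^2\). Take \(D'\) and \(b\) as in \eqref{eq:anderson}. Choose \(T\), supported in a larger disc, such that the discs \(T^k(D')\), \(k\in\Z\), are disjoint and converge to a point as \(k\to+\infty\). Put \(P=\prod_{n\geq1}T^na(g_n)T^{-n}\in H\). Then \(T^{-n}PT^n\) is the product of \(a(g_n)\) and a homeomorphism equal to the identity on \(D'\). Hence \(g_n=[T^{-n}PT^n,b]\) and \(|g_n|\leq4n|T|+2|P|+2|b|\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
If the orbit \(Ho\) is bounded, take \(\varphi=0\). Assume that it is unbounded. Let \(V\) be a neighbourhood of the identity whose elements move \(o\) by at most \(C\). Since \(V\) generates \(H\), the orbit is coarsely connected. A coarsely connected subset of a tree is at finite Hausdorff distance from its convex hull, so \(Ho\) is quasi-convex in \(X\). By (H2), the group \(H\) contains a loxodromic element.

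Let \(\xi\in\partial X\) be a limit point of \(Ho\). We claim that \(g\mapsto g\xi\) is continuous; compare \cite[\S6]{LT} for the fine curve graph. Given \(r>0\), choose \(x=go\) with \((x|\xi)_o\geq r\). Any \(u\in V\cap gVg^{-1}\) moves both \(o\) and \(x\) by at most \(C\). Hence \((x|u\xi)_o\geq r-2C\), and \((\xi|u\xi)_o\geq r-C'\) with \(C'\) independent of \(r\). This proves continuity at the identity, and therefore everywhere.

As \(H\) is connected and \(\partial X\) is totally disconnected, \(H\) fixes every limit point. By (H1) there are exactly two of them, namely the endpoints of a quasi-axis of our loxodromic element. All translates of this quasi-axis are uniformly close to it, so \(Ho\) lies in a bounded neighbourhood of it. The quasi-morphism \(\beta\) given by (H3) for one endpoint thus satisfies \(|\beta(g)|=d(o,go)+O(1)\). Its homogenisation is the required \(\varphi\).

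If the action is cobounded, then \(X\) is coarsely equivariantly quasi-isometric to the quasi-line that \cite[Lemma~4.15]{ABO} associates with \(\varphi\), and that lemma realises every non-zero \(\varphi\). Proportional quasi-morphisms give equivalent actions. Conversely, suppose that \(\varphi\) and \(\psi\) give equivalent actions, so that \(\psi\) is bounded wherever \(\varphi\) is. Fix \(f\) with \(\varphi(f)\neq0\). Every element of \(H\) has the form \(f^nk\) with \(|\varphi(k)|\leq|\varphi(f)|+D(\varphi)\). Hence \(\psi-\frac{\psi(f)}{\varphi(f)}\varphi\) is bounded, and it vanishes by homogeneity.
\end{proof}

\begin{remark}\label{rem:barrier}
The proof in \cite[\S4.2]{JL} that the fine projection complex is a quasi-tree uses a barrier proposition: a path that stays at distance at least \(4\) from a vertex \(Z\) has uniformly bounded projection to \(Z\). This cannot hold once some vertex \(X\) is at distance at least \(4\) from \(Z\). Indeed, let \(g_t\) be an isotopy supported in \(Z\), from the identity to a high power of a loxodromic element of the fine curve graph of \(Z\). For closely spaced times, the subsurfaces \(g_t(X)\) form a path at constant distance from \(Z\), and its endpoints have arbitrarily distant projections. The analogous proposition is used in \cite[\S5]{JL} for the blown-up complex.
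\end{remark}

\section{Twisting in annuli}

This section develops a fine version of annular projections. No transversality is required.

\subsection{Twisting numbers}

In this section and the next, an \emph{annulus} is an orientation-preserving embedding \(A\colon\R/\Z\times[0,1]\to S\) with essential core. Its \emph{class} is the simple closed geodesic isotopic to the core. A \emph{strip} over \(A\) is a lift \(\wt A\colon\R\times[0,1]\to\Hy\), which we often identify with its image. Its stabiliser is generated by the element \(t\in\Gamma\) with \(t\wt A(s,u)=\wt A(s+1,u)\), and its \emph{axis} is the axis of \(t\). The two components of \(\Hy\setminus\wt A\) are its \emph{sides}. Distinct strips over \(A\) are disjoint and have distinct axes.

A \emph{crossing arc} is an arc \(\gamma\subset\wt A\) that meets \(\partial\wt A\) exactly in its endpoints \(\wt A(s_0,0)\) and \(\wt A(s_1,1)\). We orient it from the first endpoint to the second, and put \(\tw(\gamma)=s_1-s_0\). Reparametrising by \((s,u)\mapsto(-s,1-u)\) does not change \(\tw(\gamma)\). An open interval of length greater than \(n\) contains \(n\) consecutive integers, which gives the following.
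\begin{enumerate}[label=(T)]
\item If \(\tw(\delta)-\tw(\gamma)>n\), then for \(n\) consecutive integers \(k\) the arc \(t^k\delta\) starts strictly to the left of \(\gamma\) and ends strictly to its right. In particular it meets the interior of \(\gamma\).
\end{enumerate}

Let \(\mu=g\mu_0\), where \(g\in G\) and \(\mu_0\) is a geodesic lamination crossing the class of \(A\). The \emph{leaves} of \(\mu\) are the images under \(\wt g\) of the lifts of the leaves of \(\mu_0\). Some leaf contains a crossing arc of \(\wt A\). Two crossing arcs contained in leaves are equal or have disjoint interiors, so their twists differ by at most \(1\) by (T). We define \(\tau_A(\mu)\) to be the supremum of these twists. It does not depend on the strip, and
\[\tau_{gA}(g\mu)=\tau_A(\mu)\qquad\text{for all }g\in G.\]

Call a geodesic lamination \emph{filling} if it crosses every simple closed geodesic. Let \(Z\) be the set of all \(G\)-translates of filling geodesic laminations, so that every \(\tau_A\) is defined on \(Z\). We fix a filling geodesic lamination \(\lambda\) as a base point.

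\begin{lemma}\label{lem:lip}
Let \(\ell\) be a lift of a simple closed geodesic \(c\), let \(p\) be the nearest point projection to \(\ell\), and let \(\rho>0\). There is a constant \(C\) with the following property. If \(u\in G\) satisfies \(d(p(\wt ux),p(x))\leq\rho\) for all \(x\in\Hy\), then \(|\tau_B(u\lambda)-\tau_B(\lambda)|\leq C\) for every annulus \(B\) of class \(c\).
\end{lemma}
\begin{proof}
Let \(t\) generate the stabiliser of \(\ell\), and fix a leaf \(l\) of \(\lambda\) crossing \(\ell\). Since \(p(l)\) is bounded, \(\wt u(l)\) meets at most \(n\) of the translates \(t^kl\), where \(n\) depends only on \(c\) and \(\rho\). Both \(l\) and \(\wt u(l)\) contain crossing arcs of the strip over \(B\) with axis \(\ell\). By (T), their twists differ by at most \(n+1\). Take \(C=n+2\).
\end{proof}

Two geodesic laminations can only twist around each other in one direction.

\begin{lemma}\label{lem:sign}
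Let \(c\) be a simple closed geodesic.
\begin{enumerate}[label=(\alph*)]
\item If \(\mu,\nu\) are geodesic laminations crossing \(c\), there are no annuli \(B,B'\) of class \(c\) with \(\tau_B(\nu)-\tau_B(\mu)>3\) and \(\tau_{B'}(\nu)-\tau_{B'}(\mu)<-3\).
\item If \(b\) is a simple closed geodesic crossing \(c\), there is a filling geodesic lamination \(\mu\) such that \(|\tau_B(\mu)-\tau_B(b)|\leq3\) for all annuli \(B\) of class \(c\).
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a lift \(\ell\) of \(c\) and a generator \(t\) of its stabiliser. Identify the closed disc \(\Hy\cup\partial\Hy\), minus the endpoints of \(\ell\), with \(\R\times[0,1]\), preserving orientation and making \(t\) the unit translation. A geodesic \(l\) crossing \(\ell\) is a crossing arc of this strip, so it has an orientation and a twist \(\tw_\infty(l)\). Let \(l,m\) be any leaves of \(\mu,\nu\) crossing \(\ell\). We claim that
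\begin{equation}\label{eq:sign}
\tau_B(\nu)-\tau_B(\mu)>3\quad\Longrightarrow\quad\tw_\infty(m)-\tw_\infty(l)>1.
\end{equation}
Reparametrise \(B\), if necessary, so that \(t\) is the unit translation of its strip with axis \(\ell\). Then \(l\) and \(m\) contain crossing arcs \(\gamma\) and \(\delta\) of this strip with matching orientations, and \(\tw(\delta)-\tw(\gamma)>2\). By (T), for two consecutive \(k\), the arc \(t^k\delta\) passes from the left of \(\gamma\) to its right. Distinct geodesics meet at most once, so the whole geodesic \(t^km\) starts to the left of \(l\) and ends to its right. As this holds for two consecutive \(k\), we get \eqref{eq:sign}.

Part (a) follows by applying \eqref{eq:sign} in both orders. For (b), filling laminations are dense among projective measured laminations, so one of them has a leaf as close as we wish to a given lift of \(b\) crossing \(\ell\). The two values of \(\tw_\infty\) then differ by less than \(1\), and we apply \eqref{eq:sign} in both orders again.
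\end{proof}

\subsection{Behrstock inequality for entangled annuli}

\begin{definition}
Two annuli \(A,B\) are \emph{entangled} if they have strips \(\wt A,\wt B\) with distinct axes such that each side of \(\wt A\) meets each side of \(\wt B\).
\end{definition}

This depends only on the images of the annuli. It always holds when their classes cross. It can also hold when the classes are disjoint or equal, and this is what will let us treat pairs of pants. The next proof is modelled on Leininger's proof of Behrstock's inequality, see \cite{Man}.

\begin{proposition}\label{prop:behrstock}
If \(A\) and \(B\) are entangled, there are \(r_A,r_B\in\R\) such that every \(\mu\in Z\) satisfies
\[\min\big\{|\tau_A(\mu)-r_A|,\ |\tau_B(\mu)-r_B|\big\}\leq3.\]
\end{proposition}
\begin{proof}
Take strips as in the definition, and let \(t\) generate the stabiliser of \(\wt A\). The strip \(t\wt B\) is different from \(\wt B\), so it lies in one side of \(\wt B\). Let \(b\) be the boundary line of \(\wt B\) that is not adjacent to this side. Each side of \(\wt A\) is connected and meets both sides of \(\wt B\), so it meets \(b\). Hence \(b\) contains a crossing arc \(\beta\) of \(\wt A\). Likewise, \(\partial\wt A\) contains a crossing arc \(\alpha\) of \(\wt B\). Put \(r_A=\tw(\beta)\) and \(r_B=\tw(\alpha)\).

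Suppose that \(|\tau_A(\mu)-r_A|>3\), and let \(\gamma\) be a crossing arc of \(\wt A\) in a leaf of \(\mu\). Then \(|\tw(\gamma)-\tw(\beta)|>2\). By (T), after translating \(\gamma\), we may assume that it meets both \(\beta\) and \(t\beta\). By the choice of \(b\), it then contains a crossing arc \(\gamma'\) of \(\wt B\).

The translates of \(\alpha\) under the stabiliser of \(\wt B\) lie in pairwise disjoint strips over \(A\). Since \(\gamma'\subset\wt A\), it meets at most one of them. By (T), we get \(|\tw(\gamma')-\tw(\alpha)|\leq2\), and so \(|\tau_B(\mu)-r_B|\leq3\).
\end{proof}

\subsection{Annuli in a subsurface}

The \emph{boundary geodesics} of an essential subsurface are the geodesics isotopic to its boundary curves. Let \(\Sigma\) be connected, essential and not an annulus. One component \(\Sigma^\circ\) of the complement of its boundary geodesics is isotopic to \(\inte\Sigma\), and we place \(\Sigma\) inside \(\Sigma^\circ\).

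If \(\Sigma\) is not a pair of pants, put \(m=2\) and choose simple closed geodesics \(c_1,c_2\) that fill \(\Sigma^\circ\). If \(\Sigma\) is a pair of pants, put \(m=3\) and let \(c_1,c_2,c_3\) be the geodesics isotopic to its three boundary curves. At least two of these are distinct. In both cases:
\begin{enumerate}[label=(F)]
\item A simple closed geodesic that crosses no \(c_i\) is disjoint from \(\Sigma^\circ\).
\end{enumerate}

\begin{lemma}\label{lem:position}
Let \(W\) be a connected essential subsurface that cannot be isotoped off \(\Sigma\).
\begin{enumerate}[label=(\alph*)]
\item If \(\Sigma\) cannot be isotoped into \(W\), then a boundary geodesic of \(W\) crosses some \(c_i\).
\item If \(W\) is neither an annulus nor isotopic to \(\Sigma\), then one of the curves \(c'_j\) chosen for \(W\) crosses some \(c_i\).
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise, by (F), the set \(\Sigma^\circ\) lies in one component of the complement of the boundary geodesics of \(W\). So \(\Sigma\) can be isotoped into \(W\) or off \(W\).

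(b) Otherwise the \(c'_j\) miss \(\Sigma^\circ\) by (F), so they cross no boundary geodesic of \(\Sigma\). By (F) for \(W\), these geodesics miss \(W^\circ\). Hence \(W^\circ\subset\Sigma^\circ\). By symmetry \(W^\circ=\Sigma^\circ\), a contradiction.
\end{proof}

\begin{lemma}\label{lem:choice}
There are pairwise entangled annuli \(A_1,\dots,A_m\) in \(\inte\Sigma\), of classes \(c_1,\dots,c_m\), with the following property. For all \(g,g'\in G\), one of \(gA_1,gA_2\) is entangled with one of \(g'A_1,g'A_2\).
\end{lemma}
\begin{proof}
If \(m=2\), any choice works because \(c_1\) crosses \(c_2\). Let \(\Sigma\) be a pair of pants, and start with annuli \(A_i\) parallel to its three boundary curves. Fix a component \(P\) of the preimage of \(\Sigma^\circ\) in \(\Hy\), and let \(P_0\subset P\) be the preimage of \(\inte\Sigma\). Each geodesic \(\ell\) bounding \(P\) has a \emph{type} \(i\in\{1,2,3\}\), given by the corresponding boundary curve, and cuts off an open interval \(I_\ell\subset\partial\Hy\). These intervals are disjoint. Let \(D_\ell\) be the side facing \(I_\ell\) of the strip over \(A_i\) with axis \(\ell\).

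Suppose that \(k\neq\ell\) and that \(\wt gD_k\) meets \(\wt g'D_\ell\). Then the corresponding translated annuli are entangled, since the other three pairs of sides meet near \(I_k\), near \(I_\ell\), and near any third interval.

The intervals of each type accumulate on the whole limit set of \(P\). So there are \(k,k'\) of type \(1\) and \(\ell,\ell'\) of type \(2\) such that \(I_k,I_{k'},I_\ell,I_{\ell'}\) are distinct and occur in this cyclic order. Let \(j\) have type \(3\). Choose \(x,x'\in P_0\) with distinct images in \(S\). The lifts of \(G_\Sigma\) act transitively on such pairs, because the space of pairs is connected and the orbits are open. Each of the sets \(D\) meets \(P_0\). After moving each \(A_i\) by an element of \(G_\Sigma\), we may therefore assume that
\[x\in D_k\cap D_\ell\cap D_j\quad\text{and}\quad x'\in D_{k'}\cap D_{\ell'}.\]
Now the \(A_i\) are pairwise entangled. The connected open set \(\wt g(D_k\cup D_\ell)\) contains a line from \(I_k\) to \(I_\ell\), and \(\wt g'(D_{k'}\cup D_{\ell'})\) contains a line from \(I_{k'}\) to \(I_{\ell'}\). These lines must meet, which proves the last assertion.
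\end{proof}

\section{Hyperbolic graphs from curtains}

In this section we turn twisting numbers into a hyperbolic Cayley graph and prove Theorem~\ref{thm:family}. The same construction gives a quasi-morphism for a pair of pants.

\subsection{Chains of curtains}

The arguments of this subsection are adapted from \cite{Gen,PSZ,PZ}. A \emph{curtain} is a pair \(h=(h^-,h^+)\) of disjoint subsets of \(Z\), and its \emph{reverse} is \((h^+,h^-)\). It \emph{separates \(P\) from \(P'\)} if \(P\subset h^-\) and \(P'\subset h^+\). Two curtains \(h,k\) \emph{cross} if all four sets \(h^\pm\cap k^\pm\) are non-empty. We write \(h<k\) if \(h^+\cup k^-=Z\). This relation is transitive, and it implies \(h^-\subset k^-\) and \(k^+\subset h^+\). A \emph{chain} is a sequence \(h_1<\dots<h_r\).

Let \(\HH\) be a set of curtains, no two of which cross. Let \(n(P,P')\) be the supremum of the lengths of chains in \(\HH\) whose members all separate \(P\) from \(P'\). We abbreviate \(\{y,z\}\) to \(yz\).

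\begin{lemma}\label{lem:chains}
For all \(w,x,y,z\in Z\), we have
\begin{gather}
n(x,yz)+n(xz,y)-2\ \leq\ n(x,y)\ \leq\ n(x,yz)+n(xz,y)+1,\label{eq:tripod}\\
n(z,xy)\ \geq\ \min\{n(z,xw),n(z,yw)\}-1.\label{eq:four}
\end{gather}
In particular, \(n(x,y)\leq n(x,z)+n(z,y)+1\).
\end{lemma}
\begin{proof}
Given a chain separating \(x\) from \(y\), consider its first member \(h\) with \(z\notin h^+\), if there is one. The earlier members separate \(x\) from \(yz\), and the later ones separate \(xz\) from \(y\). This gives the upper bound in \eqref{eq:tripod}.

For the lower bound, let \(h_1<\dots<h_p\) separate \(x\) from \(yz\), and let \(k_1<\dots<k_q\) separate \(xz\) from \(y\). We may assume that \(p,q\geq2\), and it suffices to show that \(h_{p-1}<k_2\). A point outside \(h_{p-1}^+\cup k_2^-\) would lie in \(h_p^-\cap k_1^+\). The points \(x,y,z\) lie in the other three intersections, so \(h_p\) and \(k_1\) would cross.

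For \eqref{eq:four}, let \(h_1<\dots<h_r\) separate \(z\) from \(xw\), and let \(k_1<\dots<k_r\) separate \(z\) from \(yw\), with \(r\geq2\). If \(y\in h_{r-1}^+\) or \(x\in k_{r-1}^+\), then \(n(z,xy)\geq r-1\). Otherwise \(y\in h_r^-\) and \(x\in k_r^-\), and the points \(w,x,y,z\) show that \(h_r\) and \(k_r\) cross.
\end{proof}

\subsection{Construction}

Let \(\Sigma\) be connected, essential and not an annulus. Take \(A_1,\dots,A_m\) from Lemma~\ref{lem:choice} and write \(\tau_i=\tau_{A_i}\). By Proposition~\ref{prop:behrstock}, there is \(\theta\geq\max_i|\tau_i(\lambda)|\) such that
\begin{equation}\label{eq:theta}
\min\{|\tau_i(\mu)|,|\tau_j(\mu)|\}\leq\theta\qquad\text{for all }\mu\in Z\text{ and }i\neq j.
\end{equation}
Enlarge \(A_i\) to an annulus \(A_i^+\subset\inte\Sigma\) by attaching a second annulus along one boundary curve. For an integer \(N>0\), let \(f_i\) act on \(A_i\) by \(A_i(s,u)\mapsto A_i(s+Nu,u)\), on the second annulus by the opposite twist, and trivially elsewhere. Then \(f_i\in G_\Sigma\) and \(\tau_i(f_i\mu)=\tau_i(\mu)+N\). We say that the letters \(f_i^{\pm1}\) have \emph{class} \(c_i\).

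Let \(V\) be the set of \(u\in G\) such that \(\wt u\) has displacement at most \(1\). It generates \(G\). There is a constant \(C_\Sigma\), independent of \(N\), such that every annulus \(B\) of class \(c_i\) satisfies
\begin{equation}\label{eq:step}
|\tau_B(gu\lambda)-\tau_B(g\lambda)|\leq C_\Sigma
\end{equation}
whenever \(g\in G\) and either \(u\in V\) or \(u=f_j^{\pm1}\) with \(c_j\neq c_i\). Indeed, we may assume \(g=1\) by equivariance, and we apply Lemma~\ref{lem:lip}. For \(u\in V\), its hypothesis holds with \(\rho=1\). The map \(\wt f_j\) only moves points within strips over \(A_j^+\). These are uniformly close to lifts of \(c_j\), whose projections to a lift of \(c_i\neq c_j\) have uniformly bounded diameter.

We now fix \(N\) with \(N-2\theta>2C_\Sigma+9\). For a letter \(x=f_i^\varepsilon\), where \(\varepsilon=\pm1\), define the curtain
\[e_x=\big(\{\mu\in Z:\varepsilon\tau_i(\mu)\leq\theta\},\ \{\mu\in Z:\varepsilon\tau_i(\mu)\geq N-\theta\}\big).\]
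It separates \(\lambda\) from \(x\lambda\), and its reverse is \(xe_{x^{-1}}\). We call \(ge_x\) an \emph{elementary curtain} of \(\Sigma\), with annulus \(B=gA_i\), class \(c_i\) and sign \(\varepsilon\). If it separates \(\mu\) from \(\nu\), then
\begin{equation}\label{eq:width}
\varepsilon\big(\tau_B(\nu)-\tau_B(\mu)\big)>2C_\Sigma+9.
\end{equation}

Let \(x=f_i^\varepsilon\) and let \(y\neq x^{-1}\) be another letter. The complement of \(x^{-1}e_x^+\) is \(\{\varepsilon\tau_i<-\theta\}\). It is contained in \(e_y^-\): this is clear if \(y=x\), and follows from \eqref{eq:theta} otherwise. Thus \(e_x<xe_y\). Every reduced word \(w=x_1\cdots x_r\) therefore gives a chain
\begin{equation}\label{eq:word}
e_{x_1}<x_1e_{x_2}<\dots<x_1\cdots x_{r-1}e_{x_r}
\end{equation}
separating \(\lambda\) from \(w\lambda\). Apply this to the cyclically reduced word
\[v=v_\Sigma=(f_1\cdots f_m\,f_1^{-1}\cdots f_m^{-1})^2.\]
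If \(e_1<\dots<e_{4m}\) is its chain, we put \(h_\Sigma=(e_1^-,e_{4m}^+)\) and call the \(e_j\) the \emph{layers} of \(h_\Sigma\). Translates of \(h_\Sigma\) and their reverses have layers in the obvious way. Replacing each member of a chain of such curtains by its layers gives a chain of elementary curtains.

Finally, let \(\Y\) be a collection of connected essential subsurfaces, none an annulus, such that no member can be isotoped into another member or off another member. Perform the construction for each \(\Sigma\in\Y\). Let \(\HH\) consist of all \(G\)-translates of the curtains \(h_\Sigma\), together with their reverses.

\subsection{Geometric properties}

\begin{lemma}\label{lem:nocross}
No two curtains of \(\HH\) cross, and \(n\) is finite on pairs of points of \(G\lambda\).
\end{lemma}
\begin{proof}
Consider two elementary curtains whose annuli \(A,B\) are entangled. Since \(N-2\theta>6\), the inequality \(|\tau_A-r_A|>3\) holds on one of the two halves of the first curtain. Likewise \(|\tau_B-r_B|>3\) holds on one half of the second. These halves are disjoint by Proposition~\ref{prop:behrstock}, so the two curtains do not cross.

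If \(h,k\in\HH\) crossed, every layer of \(h\) would cross every layer of \(k\). But some pair of layers has entangled annuli. If \(h\) and \(k\) come from different members of \(\Y\), this follows from Lemma~\ref{lem:position}(b). If they come from the same \(\Sigma\), it follows from Lemma~\ref{lem:choice}, because the annuli of the first two layers of \(h_\Sigma\) have images \(f_1A_1\) and \(f_1A_2\).

By \eqref{eq:step} and \eqref{eq:width}, we have \(n(g\lambda,gu\lambda)=0\) for \(u\in V\). Finiteness follows from Lemma~\ref{lem:chains}.
\end{proof}

The next lemma is the reason for the alternating signs in \(v\).

\begin{lemma}\label{lem:stab}
Let \(b\) be a simple closed geodesic crossing one of the curves \(c_i\) of \(\Sigma\), and let \(w\in G\) preserve \(b\). Then no translate of \(h_\Sigma\) or of its reverse separates \(\lambda\) from \(w\lambda\).
\end{lemma}
\begin{proof}
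Replacing \(w\) by \(w^{-1}\), it suffices to treat a translate of \(h_\Sigma\). Take \(\mu\) from Lemma~\ref{lem:sign}(b) for \(c=c_i\). Applying that statement to \(B\) and to \(w^{-1}B\), we get
\[|\tau_B(\mu)-\tau_B(w\mu)|\leq6\qquad\text{for every }B\text{ of class }c_i.\]
Suppose that the translate separates \(\lambda\) from \(w\lambda\). The four letters \(f_i^{\pm1}\) of \(v\) give layers \(k_1<k_2<k_3<k_4\) of class \(c_i\) with alternating signs. We have \(\mu\in k_2^+\) or \(\mu\in k_3^-\).

In the first case, \(k_1\) and \(k_2\) both separate \(\lambda\) from \(\mu\). By \eqref{eq:width}, this contradicts Lemma~\ref{lem:sign}(a). In the second case, \(k_3\) and \(k_4\) both separate \(\mu\) from \(w\lambda\). By \eqref{eq:width}, the difference \(\tau_B(w\lambda)-\tau_B(w\mu)\) is greater than \(3\) for one of their annuli and less than \(-3\) for the other. Translating by \(w^{-1}\), we again contradict Lemma~\ref{lem:sign}(a).
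\end{proof}

\begin{lemma}\label{lem:order}
Let \(x_1\cdots x_r\) be the reduced word of a non-zero power \(w\) of \(v_\Sigma\). Let \(k_1<\dots<k_s\) be elementary curtains of \(\Sigma\) separating \(\lambda\) from \(w\lambda\). Then there are indices \(i_1\leq\dots\leq i_s\) such that \(x_{i_j}\) has the same class as \(k_j\).
\end{lemma}
\begin{proof}
Put \(z_i=x_1\cdots x_i\lambda\) for \(0\leq i\leq r\). Let \(b_j\) be the first index with \(z_{b_j}\in k_j^+\), and let \(a_j\) be the last index before \(b_j\) with \(z_{a_j}\in k_j^-\). Since \(k_j<k_{j+1}\), we have \(b_j\leq b_{j+1}\) and \(z_{b_j-1}\in k_{j+1}^-\). Hence \(b_j\leq a_{j+1}+1\), and it suffices to find \(i_j\) with \(a_j<i_j\leq b_j\).

Any three consecutive letters of \(w\) include all the classes. So if no letter in this range has the class of \(k_j\), the range contains at most two letters. By \eqref{eq:step}, the twisting number in the annulus of \(k_j\) then changes by at most \(2C_\Sigma\) from \(z_{a_j}\) to \(z_{b_j}\). This contradicts \eqref{eq:width}.
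\end{proof}

\begin{corollary}\label{cor:short}
Every \(h\in\HH\) separates a point \(y^-\in G\lambda\) from a point \(y^+\in G\lambda\) with \(n(y^-,y^+)\leq11\).
\end{corollary}
\begin{proof}
It suffices to show that \(n(\lambda,v_\Sigma\lambda)\leq11\). The element \(v_\Sigma\) preserves the boundary geodesics of \(\Sigma\). By Lemmas~\ref{lem:position}(a) and~\ref{lem:stab}, no curtain coming from another member of \(\Y\) separates \(\lambda\) from \(v_\Sigma\lambda\). Given a chain of curtains coming from \(\Sigma\), apply Lemma~\ref{lem:order} to its layers. Each curtain has layers of two distinct classes, so the index increases at least once within each curtain. The word \(v_\Sigma\) has at most \(12\) letters.
\end{proof}

\subsection{Hyperbolicity}

From now on we write \(g\) in place of \(g\lambda\) in expressions involving curtains. Put \(d(g,g')=n(g,g')+1\) for distinct \(g,g'\in G\), and \(d(g,g)=0\). By Lemmas~\ref{lem:chains} and~\ref{lem:nocross}, this is a left-invariant metric on \(G\).

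\begin{proposition}\label{prop:cayley}
The metric \(d\) is bi-Lipschitz equivalent to the word metric of a hyperbolic Cayley graph of \(G\).
\end{proposition}
\begin{proof}
Since \(\HH\) is closed under reversal, \(n\) is symmetric. By \eqref{eq:tripod}, the distance \(d(x,y)\) differs from \(n(x,yz)+n(y,xz)\) by at most \(2\). Hence \((x|y)_z\) differs from \(n(z,xy)\) by at most \(3\), and \((G,d)\) is hyperbolic by \eqref{eq:four}. Embed it isometrically in a geodesic hyperbolic space \(X\).

Let \(x\neq y\) be elements of \(G\), and let \(h_1<\dots<h_r\) separate \(x\) from \(y\), with \(r=d(x,y)-1\). Take \(y_i^\pm\in G\) for \(h_i\) as in Corollary~\ref{cor:short}. We claim that \(n(y_i^-,xy)\leq12\). Suppose that \(k_1<\dots<k_{13}\) separate \(y_i^-\) from \(xy\). Since \(n(y_i^-,y_i^+)\leq11\), we have \(y_i^+\notin k_{12}^+\), and so \(y_i^+\in k_{13}^-\). The points \(x,y,y_i^-,y_i^+\) then show that \(h_i\) and \(k_{13}\) cross. This proves the claim.

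Thus \((x|y)_{y_i^-}\leq15\). We also have \(d(y_i^-,y)\geq r-i+1\) and \(d(x,y_i^-)\geq d(x,y_i^+)-12\geq i-12\). Together these give \(|d(x,y_i^-)-i|\leq30\). So \(y_i^-\) is uniformly close to the point at distance \(i\) from \(x\) on a geodesic \([x,y]\subset X\). Hence consecutive terms of \(x,y_1^-,\dots,y_r^-,y\) are at distance at most a constant \(\rho\geq1\), independent of \(x\) and \(y\).

The word metric of \(\{g:d(1,g)\leq\rho\}\) therefore lies between \(d/\rho\) and \(d\). Its Cayley graph is geodesic and embeds quasi-isometrically in \(X\), so it is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Clearly (ii) implies (i). Isotopic subsurfaces give conjugate subgroups, nested subsurfaces give nested subgroups, and disjoint subsurfaces give commuting subgroups. So (i) implies (iii) by (H1).

Assume (iii). If \(\W\) is empty, take all of \(G\) as a generating set. Otherwise, note that \(\W\) contains no annulus, since an annulus can be isotoped off itself. Every member of \(\W\) contains a minimal member, because along a strictly decreasing sequence the union of the boundary geodesics is a strictly increasing multicurve. Let \(\Y\) consist of one representative of each minimal member, and take the graph of Proposition~\ref{prop:cayley}.

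Let \(\Sigma\in\Y\) and \(v=v_\Sigma\). By \eqref{eq:word}, if a reduced word \(w\) contains \(k\) disjoint subwords \(v^{\pm1}\), then \(d(1,w)\geq k\). So \(v\) is loxodromic. For \(a,b\in\Z\), at most one letter of \(v^b\) cancels when we reduce \(v^{-a}f_1v^b\). Hence \(d(v^a,f_1v^b)\geq|b|-1\), and \(v\) and \(f_1vf_1^{-1}\) have no common fixed point on the boundary. Thus \(G_\Sigma\) is of general type, and the same follows for every member of \(\W\).

Now let \(W\notin\W\) be connected and essential. If \(W\) can be isotoped off a member of \(\Y\), then \(G_W\) is elliptic by (H1). Otherwise, isotope \(W\) off its own boundary geodesics, so that \(G_W\) preserves them. No member of \(\Y\) can be isotoped into \(W\). By Lemmas~\ref{lem:position}(a) and~\ref{lem:stab}, we get \(d(1,w)\leq1\) for all \(w\in G_W\).
\end{proof}

\subsection{Application to quasi-morphisms}

We now count oriented curtains, in the manner of Brooks \cite{Bro} and Bestvina--Fujiwara \cite{BF}.

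\begin{proposition}\label{prop:pants}
Let \(\Sigma\subset S\) be an essential pair of pants with three distinct boundary geodesics. Then \(\scl_G(v_\Sigma)>0\).
\end{proposition}
\begin{proof}
Take \(\Y=\{\Sigma\}\), and define \(n\) using only the translates of \(h_\Sigma\), without adding their reverses. Lemmas~\ref{lem:chains} and~\ref{lem:nocross} still apply. Put \(q(x,y)=n(x,y)-n(y,x)\). Given \(x,y,z\in G\), let \(a_x=n(x,yz)-n(yz,x)\), and define \(a_y,a_z\) similarly. By \eqref{eq:tripod}, we have \(|q(x,y)-a_x+a_y|\leq3\), and likewise for the other two pairs. Hence \(g\mapsto q(1,g)\) is a quasi-morphism of defect at most \(9\).

Let \(v=v_\Sigma\) and \(k>0\). By \eqref{eq:word}, we have \(n(1,v^k)\geq k\). Consider a chain of \(r\geq1\) translates of \(h_\Sigma\) separating \(1\) from \(v^{-k}\). Its \(12r\) layers have classes \(c_1,c_2,c_3,c_1,\dots\), whereas the \(12k\) letters of \(v^{-k}\) have classes \(c_3,c_2,c_1,c_3,\dots\). So consecutive indices in Lemma~\ref{lem:order} differ by at least \(2\), and \(2(12r-1)\leq12k-1\). Since \(n(v^k,1)=n(1,v^{-k})\), we obtain \(q(1,v^k)\geq k/2-1\). The homogenisation is therefore at least \(1/2\) at \(v\).
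\end{proof}

\section{Lifting to subsurface covers}

In this last section we prove Theorems~\ref{thm:ext} and~\ref{thm:formula}. Their proofs are independent of the three preceding sections.

\subsection{A retraction up to annuli}

\begin{proposition}\label{prop:lift}
Let \(\Sigma\subsetneq S\) be an essential subsurface. There are a closed collar \(\A\subset\Sigma\) of \(\partial\Sigma\) and homomorphisms
\[L\colon G\to G_\Sigma,\qquad\sigma\colon G_\Sigma\to G_\Sigma,\qquad\kappa\colon G_\Sigma\to G_\A\]
with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The image of \(\sigma\) commutes with \(G_\A\), and \(L(f)=\sigma(f)\kappa(f)\) for all \(f\in G_\Sigma\).
\item There is a sequence \(k_j\in G_\Sigma\) such that, for each \(f\in G_\Sigma\), we have \(\sigma(f)=k_jfk_j^{-1}\) for all large \(j\).
\end{enumerate}
\end{proposition}
\begin{proof}
Let \(\Sigma_i\) be a component of \(\Sigma\). Let \(\Gamma_i<\Gamma\) be its fundamental group, and let \(\Omega_i\subset\partial\Hy\) be the complement of the limit set of \(\Gamma_i\). Then \((\Hy\cup\Omega_i)/\Gamma_i\) is a compact surface. The inclusion of \(\Sigma_i\) lifts to an embedding into its interior, and this embedding is a homotopy equivalence. So the disjoint union of these compact surfaces can be written as \(\Sigma\cup(\partial\Sigma\times[0,1])\). Attach one more collar to obtain \(\Sigma^+=\Sigma\cup(\partial\Sigma\times[0,2])\).

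For \(g\in G\), the lift \(\wt g\) descends to each \((\Hy\cup\Omega_i)/\Gamma_i\) and is the identity on the boundary. Extend it by the identity to a homeomorphism \(\hat g\) of \(\Sigma^+\). Along an isotopy, the lifts have uniformly bounded displacement, so they extend to an isotopy as well. Thus \(g\mapsto\hat g\) is a homomorphism \(G\to G_{\Sigma^+}\).

For \(f\in G_\Sigma\), lift an isotopy with compact support in \(\inte\Sigma\). The lifted isotopy is the original one on \(\Sigma\subset\Sigma^+\), and it is stationary near \(\partial\Sigma\). Hence \(\hat f\) is the product of \(f\) and an element of \(G_{\partial\Sigma\times[0,2]}\), and both factors are homomorphisms in \(f\).

Let \(J\colon\Sigma^+\to\Sigma\) be a homeomorphism that only shrinks the radial coordinate of a long collar. Put \(\A=J(\partial\Sigma\times[0,2])\), \(L(g)=J\hat gJ^{-1}\) and \(\sigma(f)=JfJ^{-1}\), where \(f\) is extended to \(\Sigma^+\) by the identity. This gives (a). On any compact subset of \(\inte\Sigma\), the map \(J\) agrees with a radial homeomorphism belonging to \(G_\Sigma\). An exhaustion of \(\inte\Sigma\) then gives (b).
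\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
If \(\Sigma=S\), take the identity. Otherwise take \(L\) from Proposition~\ref{prop:lift}.

For \(f\in G_\Sigma\), the element \(\sigma(f)=L(f)\kappa(f)^{-1}\) is conjugate to \(f\) in \(G_\Sigma\). By Lemma~\ref{lem:annuli}(a), we get \(\cl_{G_\Sigma}(f)\leq\cl_G(f)+2\). The inequality \(\cl_G(f)\leq\cl_{G_\Sigma}(f)\) is clear. Applying both to the powers of \(f\) gives the equality of stable commutator lengths.

(1) The map \(\varphi\circ L\) is a homogeneous quasi-morphism of defect at most \(D(\varphi)\), and it is continuous by \S\ref{subsec:homeo}. By Lemma~\ref{lem:annuli}(a), \(\varphi\) vanishes on \(G_\A\). Hence
\[\varphi(L(f))=\varphi(\sigma(f))+\varphi(\kappa(f))=\varphi(f)\qquad\text{for }f\in G_\Sigma.\]
So \(\varphi\circ L\) extends \(\varphi\), and the two defects are equal.

(2) Consider the homomorphism \(G_\Sigma\times G_\A\to G_\Sigma\) given by \((f,a)\mapsto\sigma(f)a\). Its compositions with \(f\mapsto(f,\kappa(f))\) and \(f\mapsto(f,1)\) are \(L|_{G_\Sigma}\) and \(\sigma\). These two maps into the product are sections of the projection to \(G_\Sigma\), which induces an isomorphism in bounded cohomology because \(G_\A\) is boundedly acyclic. So the two sections induce the same map, and \((L|_{G_\Sigma})^*=\sigma^*\).

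We claim that \(\sigma^*\) is the identity. Let \(\omega\) be a bounded inhomogeneous \(n\)-cocycle with \(n\geq1\), and let \(\omega_j\) be its pull-back under conjugation by \(k_j\). The standard chain homotopy for an inner automorphism is a signed sum of \(n\) evaluations of \(\omega\). It gives \(\omega_j-\omega=\delta\eta_j\) with \(\|\eta_j\|_\infty\leq n\|\omega\|_\infty\). By Proposition~\ref{prop:lift}(b), the cocycles \(\omega_j\) converge pointwise to \(\sigma^*\omega\). If \(\eta\) is the pointwise limit of the \(\eta_j\) along a non-principal ultrafilter, then \(\eta\) is bounded and \(\sigma^*\omega-\omega=\delta\eta\). This proves the claim.

Thus \(L^*\) is a right inverse of restriction. Neither map increases the seminorm, so \(L^*\) is isometric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
The case of annuli is Lemma~\ref{lem:annuli}(a). Otherwise \(\Sigma\) contains an essential pair of pants \(P\). Choose an essential pair of pants \(P'\subset S\) with three distinct boundary geodesics. By Proposition~\ref{prop:pants}, some element of \(G_{P'}\) has positive stable commutator length in \(G\), and hence in \(G_{P'}\). The groups \(G_P\) and \(G_{P'}\) are isomorphic, so Theorem~\ref{thm:ext} gives \(g\in G_P\) with \(\scl_G(g)=\scl_{G_P}(g)>0\). Bavard duality provides \(\varphi\), which is continuous by \S\ref{subsec:homeo}.
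\end{proof}

\begin{remark}
The paper \cite{JL} uses the slightly larger group \(H=\Homeo_0(\Sigma;\partial\Sigma)\), whose isotopies are only required to fix \(\partial\Sigma\) pointwise. For \(\varphi\in Q(H)\), the difference \(\varphi\circ L|_H-\varphi\) vanishes on the normal subgroup \(G_\Sigma\), so it descends to \(H/G_\Sigma\). By isotopy extension, this is a quotient of a finite power of \(\Homeo_0(S^1\times[0,1];\partial)\), which is boundedly acyclic \cite{FMN}. So the difference is a homomorphism. Thus every element of \(Q(H)/\mathrm{Hom}(H,\R)\) also extends to \(G\) with the same defect.
\end{remark}

\subsection{Homeomorphisms preserving a multicurve}

Let \(U\) be a component of the complement of a multicurve. A \emph{core} of \(U\) is a compact subsurface whose complement consists of one open annulus for each end. We abbreviate \(\cl_{\Homeo_0(U)}\) to \(\cl_U\). By isotopy extension, every element of \(\Homeo_0(U)\) agrees on any given compact set with an element of \(G_U\).

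\begin{lemma}\label{lem:ends}
If \(a\in\Homeo_0(U)\) is the identity near a core \(K\), then \(\cl_U(a)\leq4\). Moreover, every \(f\in G_U\) satisfies \(\cl_U(f)\leq\cl_{G_U}(f)\leq\cl_U(f)+2\).
\end{lemma}
\begin{proof}
Translating the support of \(a\) out to the ends gives an isotopy \(a_t\) from the identity to \(a\) that is stationary near \(K\). In each end, choose a sequence of parallel circles going to infinity, so sparse that their tracks under \(a_t\) lie in the interiors of a locally finite family of disjoint annuli in \(U\setminus K\). By isotopy extension, there is an isotopy \(b_t\), compactly supported in the interior of each of these annuli, that agrees with \(a_t\) near the circles. Then \(b_t^{-1}a_t\) is stationary near \(K\) and near the circles. So each of \(b_1\) and \(b_1^{-1}a\) lies in a product \(\prod_jG_{B_j}<\Homeo_0(U)\), for a locally finite family of annuli \(B_j\) with disjoint interiors. Applying Lemma~\ref{lem:annuli}(a) in every factor, we see that each is a product of two commutators.

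Now let \(f\in G_U\) and write \(f=\prod_{i=1}^r[a_i,b_i]\) in \(\Homeo_0(U)\). Choose \(a_i',b_i'\in G_U\) agreeing with \(a_i,b_i\) on a compact set so large that \(f'=\prod_i[a'_i,b'_i]\) agrees with \(f\) near a core. Then \(f'^{-1}f\in G_U\) is supported in a union of annuli, one for each end. By Lemma~\ref{lem:annuli}, it is a product of two commutators in \(G_U\). Hence \(\cl_{G_U}(f)\leq r+2\). The other inequality is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Distinct lifts of curves of \(C\) have distinct pairs of endpoints, and \(\wt g\) fixes \(\partial\Hy\). So \(\wt g\) preserves each of these lifts together with its two sides, and hence each component of the preimage of \(U\). Since \(\wt g\) commutes with \(\Gamma\), the orientation-preserving homeomorphism \(g|_U\) is homotopic to the identity. It is therefore isotopic to the identity \cite{Eps}.

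Let \(\A\) be a closed regular neighbourhood of \(C\). Choose \(f_U\in G_U\) agreeing with \(g\) near the core \(U\setminus\inte\A\). Put \(f=\prod_Uf_U\) and \(z=\max_U\cl_{G_U}(f_U)\), so that \(z\) is the commutator length of \(f\) in \(\prod_UG_U\). The element \(f\) belongs to \(G_\Sigma\) for a union \(\Sigma\) of sufficiently large cores. Theorem~\ref{thm:ext} therefore gives \(\cl_G(f)\leq z\leq\cl_G(f)+2\). By Lemma~\ref{lem:annuli}, the element \(f^{-1}g\) is a product of two commutators. Hence
\[\cl_G(g)-2\ \leq\ z\ \leq\ \cl_G(g)+4.\]
Applying Lemma~\ref{lem:ends} to \(f_U^{-1}g|_U\) and to \(f_U\), we also get
\[\max_U\cl_U(g|_U)-4\ \leq\ z\ \leq\ \max_U\cl_U(g|_U)+6.\]
So \(\cl_G(g)\) and \(\max_U\cl_U(g|_U)\) differ by at most \(8\). Applying this to \(g^n\) and dividing by \(n\) gives the formula for \(\scl_G(g)\).
\end{proof}

\end{document}
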